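\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\bE}{\mathbf E}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\ii}{\mathrm i}
\newcommand{\Cov}{\mathrm{Cov}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[The FLZZ formula]{The Fateev--Lukyanov--Zamolodchikov--Zamolodchikov formula for the boundary Sine-Gordon model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The boundary Sine-Gordon model describes a log-correlated field $X$ on a line with interaction $\int\cos(\beta X)$, or equivalently a one-dimensional log-gas of positive and negative charges. In 1997 Fateev, Lukyanov, A.~Zamolodchikov and Al.~Zamolodchikov conjectured an exact formula for the infinite volume expectation of $e^{\ii\beta\eta X}$. We prove this formula for all $\beta^2<1$, which is the whole range where the gas is stable, and all real charges with $\beta^2|\eta|<1$. We also obtain the large volume asymptotics of all fractional charge correlations on the circle, constants included. The proof uses the Heckman--Opdam transform to map the model, for special position dependent activities, onto a dual gas in momentum space. The formula then comes from a strong Szeg\H o theorem for the dual gas. A quantitative screening estimate allows us to continue it analytically to constant activity.
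\end{abstract}

\maketitle

\section{Introduction}

\subsection{Fractional charges in the log-gas}
Consider a neutral gas of charges $\pm1$ on the unit circle $\mathbb T$, with activity $\lambda>0$ and inverse temperature $\beta^2$. If real charges $\eta_1,\dots,\eta_r$ are placed at distinct points $z_1,\dots,z_r\in\mathbb T$, its partition function is
\begin{equation}\label{gas}
Z_\lambda(\mathbf z,\boldsymbol\eta)=\sum_{n\ge0}\frac{\lambda^n}{n!}\sum_{\substack{e\in\{\pm1\}^n\\ \sum e_i=0}}\int_{\mathbb T^n}\prod_{i<j}|u_i-u_j|^{\beta^2e_ie_j}\prod_{i,l}|u_i-z_l|^{\beta^2e_i\eta_l}\prod_i|du_i|.
\end{equation}
It is finite exactly when $\beta^2<1$ and $\beta^2|\eta_l|<1$ for all $l$. We write $Z_\lambda$ when there is no external charge. By scaling, letting $\lambda\to\infty$ amounts to letting the length of the circle tend to infinity at fixed activity.

\subsection{The Sine-Gordon representation}
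Let $X$ be the Gaussian field on $\mathbb T$ with covariance $-\log|u-u'|$ and let $\vartheta$ be an independent uniform angle. The boundary Sine-Gordon model is the law of $(X,\vartheta)$ weighted by $\exp(2\lambda\int{:}\cos(\beta X+\vartheta){:})$, where the colons denote Wick ordering. Expanding the exponential gives
\begin{equation}\label{corr}
\Big\langle\prod_l{:}e^{\ii\beta\eta_lX(z_l)}{:}\Big\rangle_\lambda=\prod_{l<l'}|z_l-z_{l'}|^{\beta^2\eta_l\eta_{l'}}\,\frac{Z_\lambda(\mathbf z,\boldsymbol\eta)}{Z_\lambda}.
\end{equation}
Lacoin, Rhodes and Vargas \cite{LRV} constructed such correlation functions in finite volume when $(1+2\max|\eta_l|)\beta^2<2$. Our aim is to compute them in infinite volume.

\subsection{The FLZZ formula}
Throughout the paper we set
\[
g=\beta^2/2,\qquad \alpha=\beta^2\eta,\qquad \Delta=\Delta(\alpha)=\alpha^2/(4g),\qquad \mathsf N(t)=e^t-1+e^{(1-g)t}+e^{-gt}.
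\]
The conjecture of \cite{FLZZ} states that on the whole line $\langle{:}e^{\ii\beta\eta X}{:}\rangle=G(\alpha)\lambda^{\Delta/(1-g)}$, where
\begin{multline}\label{flzz}
G(\alpha)=\Big(\frac{2^g\pi}{\Gamma(g)}\Big)^{\frac\Delta{1-g}}\exp\int_0^\infty\Big[\frac{\mathsf N(t)\sinh^2(\alpha t/2)}{2\sinh(gt)\sinh(t)\sinh((1-g)t)}\\-\Delta\Big(\frac1{\sinh((1-g)t)}+e^{-t}\Big)\Big]\frac{dt}t.
\end{multline}
It is the boundary counterpart of the Lukyanov--Zamolodchikov formula \cite{LZ}. It was found by assuming that a reflection relation of Liouville theory persists in the Sinh-Gordon model, selecting a minimal solution of this relation, and continuing it to imaginary coupling. Even if one grants the reflection relation, it determines $G$ only up to a periodic factor.

The closest rigorous result is due to Bauerschmidt, Mason and Webb \cite{BMW}, who proved the formula of \cite{LZ} for the two-dimensional model at its free fermion point. For the Sinh-Gordon model, the leading order of a related conjecture of Lukyanov is studied in \cite{DK}. Liouville theory itself has been solved at general coupling \cite{KRV}, by a method that relies on conformal invariance, which the cosine interaction breaks. The ultraviolet analysis of \cite{LRV} has been extended to two dimensions in \cite{BRV}. To our knowledge, \eqref{flzz} had not been proved for any value of $\beta$.

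In this paper we prove \eqref{flzz} in the whole domain where \eqref{gas} is finite.

\section{Setup and results}

\subsection{Definitions}
From now on $0<g<1/2$. The proof requires position dependent activities, and it is convenient to work on the real line. We put $t=\log|x|$, we write even functions of $x$ as functions of $t$, and we describe an activity $\mu\ge0$ by its \emph{profile} $m=|x|^{1-g}\mu$. A profile is \emph{finite} if $m\le Ce^{-c|t|}$. Here and below $c,C$ are positive constants which may change from line to line. For a finite profile and a potential $\psi$, set
\[
Z(m,\psi)=\sum_{n\ge0}\frac1{n!}\sum_{\substack{e\in\{\pm1\}^n\\ \sum e_i=0}}\int_{\R^n}\prod_{i<j}|x_i-x_j|^{2ge_ie_j}\prod_ie^{e_i\psi(x_i)}\mu(x_i)\,dx_i .
\]
We have $Z(m,0)<\infty$ (see the proof of Lemma \ref{uv}). Let $\bE_m$ be the corresponding expectation, let $\nu=\sum e_i\delta_{x_i}$ and $|\nu|=\sum\delta_{x_i}$, and let
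\[
\cZ_m(\psi)=\bE_m[e^{\nu(\psi)}]=Z(m,\psi)/Z(m,0).
\]
By neutrality the gas is M\"obius covariant, with $\mu(x)|dx|^{1-g}$ invariant. In particular, the map $u=(x-\ii e^T)/(x+\ii e^T)$ identifies the circle with activity $\lambda$ and the profile $\lambda\cosh^{g-1}(t-T)$. The potential of a unit charge at $0$, compensated at the point $\ii e^T$, is
\[
\psi_T(x)=\log\frac{|x|}{|x+\ii e^T|}.
\]

\subsection{The one-point function}
We treat all the profiles $e^{at}$ with $0<a\le1-g$. Constant activity $\mu=1$ is the case $a=1-g$. For $|\alpha|<g+a$ define
\begin{equation}\label{Gstar}
\log G^*_a(\alpha)=\frac\Delta a\log\frac{2\pi}{\Gamma(g)}+\int_0^\infty\Big[\frac{\mathsf N(t)(\cosh\alpha t-1)}{4\sinh(gt)\sinh(t)\sinh(at)}-\frac\Delta a\Big(\frac1t+(1-g)e^{-t}\Big)\Big]\frac{dt}t.
\end{equation}
Since $\int_0^\infty(\frac1{\sinh t}-\frac1t)\frac{dt}t=-\log2$, the function $G^*_{1-g}$ is the function $G$ of \eqref{flzz}.

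\begin{theorem}\label{main}
Let $0<g<1/2$, $0<a\le1-g$ and $\alpha\in(-g-a,g+a)$. Then
\begin{equation}\label{defG}
G_a(\alpha):=\lim_{T\to\infty}\lim_{L\to\infty}(2e^{-T})^{\Delta}\,\cZ_{e^{at}1_{t<L}}(\alpha\psi_T)
\end{equation}
exists and equals $G^*_a(\alpha)$.
\end{theorem}

The factor $(2e^{-T})^\Delta$ gives the normalization of \cite{FLZZ}, in which the two-point function of opposite charges behaves like $|x|^{-2\Delta}$ at short distance.

\subsection{Correlation functions}
Our second result is an analogue of the Fisher--Hartwig formula for the two-component gas.

\begin{theorem}\label{multi}
Let $\beta^2<1$, let $z_1,\dots,z_r\in\mathbb T$ be distinct, and let $\alpha_l=\beta^2\eta_l\in(-1,1)$. As $\lambda\to\infty$,
\[
\Big\langle\prod_l{:}e^{\ii\beta\eta_lX(z_l)}{:}\Big\rangle_\lambda\sim\prod_lG(\alpha_l)\,\lambda^{\Delta(\alpha_l)/(1-g)}.
\]
\end{theorem}

\begin{remark}
The formula is conjectured in \cite{FLZZ} also for $1\le\beta^2<2$, where the counterterms of \cite{LRV} are needed, and for complex $\alpha$. We do not prove these extensions. Our argument uses throughout that the gas has finitely many particles.
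\end{remark}

\subsection{Organization of the paper}
Section \ref{s:est} contains the a priori estimates. In Section \ref{s:inf} we use them to show that $G_a$ exists, that distant charges decouple, and that it suffices to identify $G_a$ for $a<g$. In Section \ref{s:exact} we place two charges at $0$ and $\infty$, with profile exponents $a$ and $b$. We prove an exact reflection identity and, when $a+b=g$, an exact formula in terms of a dual gas. The asymptotics of this gas are obtained in Section \ref{s:szego}. In Section \ref{s:end} we combine the two resulting functional equations, which leave no periodic ambiguity.

\section{Correlation inequalities and screening}\label{s:est}

\subsection{Ginibre inequalities}
Let $Y$ be the Gaussian field on $\R$, modulo constants, with covariance $-2g\log|x-y|$. Its Cameron--Martin space $\cH$ has the M\"obius invariant norm $\|\psi\|^2=(2\pi g)^{-1}\int|\nabla\psi|^2$, where $\psi$ is extended harmonically to the upper half-plane. In particular
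\begin{equation}\label{H1}
\|f(t)\|\le C\|f'\|_{L^2(dt)},\qquad\|\mathrm{sgn}(x)f(t)\|\le C\|f\|_{H^1(dt)}.
\end{equation}
For $\psi\in\cH$, let $Y(\psi)$ be the Wiener integral, whose covariance with $Y(x)$ is $\psi(x)$. Let $\langle\cdot\rangle_m$ be the expectation with weight $\exp(2\int\mu\,{:}\cos(Y+\vartheta){:})$. Then
\begin{equation}\label{sg}
\cZ_m(\psi)=e^{\|\psi\|^2/2}\chi_m(\psi)\le e^{\|\psi\|^2/2},\qquad\chi_m(\psi):=\langle\cos Y(\psi)\rangle_m .
\end{equation}
We also put $v_m(\psi)=\langle Y(\psi)^2\rangle_m$.

We use Ginibre's inequality in the form given in \cite{FP}: under any centered Gaussian measure weighted by cosines with nonnegative coefficients, cosines of linear functionals are positively correlated. Thus $\chi_m(\psi)$ increases with $m$, while $v_m(\psi)$ decreases and is at most $\|\psi\|^2$. If the weight $e^{-sY(\phi)^2}$ is added, the expectation of $\cos Y(\psi)$ increases in both $m$ and $s$. We also need an inequality which, for rotators, goes back to \cite{DN}:
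\begin{equation}\label{dn}
\chi_m(\psi)^2\chi_m(\phi)^2\le\chi_m(\psi+\phi)\chi_m(\psi-\phi).
\end{equation}
To see it, regularize the field, replace $\vartheta$ by a Gaussian constant of large variance included in $Y$, and take two copies $Y,Y'$. Under the free law, $Y_\pm=(Y\pm Y')/2$ are i.i.d. The weight $\exp(4\int\mu\cos Y_+\cos Y_-)$ is a positive semidefinite kernel in $(Y_+,Y_-)$. Now \eqref{dn} is the Cauchy--Schwarz inequality applied to $e^{\ii Y_+(\psi+\phi)}e^{\ii Y_-(\psi-\phi)}$.

\begin{lemma}\label{mix}
Let $\psi\in\cH$, let $(\phi_j)$ be bounded in $\cH$, and let $m_j\le m_j'$ be finite profiles. If $\chi_{m'_j}(\psi)-\chi_{m_j}(\psi)\to0$ and $v_{m'_j}(\phi_j)\to0$, then $\chi_{m_j}(\psi+\phi_j)-\chi_{m_j}(\psi)\chi_{m_j}(\phi_j)\to0$.
\end{lemma}

\begin{proof}
With profile $m_j$ and additional weight $e^{-sY(\phi_j)^2}$, the expectation of $\cos Y(\psi)$ lies between $\chi_{m_j}(\psi)$ and $\chi_{m'_j}(\psi)+o(1)$. So $\cos Y(\psi)$ is asymptotically uncorrelated with $e^{-sY(\phi_j)^2}$ for every $s>0$. By tightness and the Stone--Weierstrass theorem, the same holds with $\cos Y(\phi_j)$. The two numbers $\chi_{m_j}(\psi\pm\phi_j)$ therefore have arithmetic mean $\chi_{m_j}(\psi)\chi_{m_j}(\phi_j)+o(1)$. By \eqref{dn} their difference tends to zero.
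\end{proof}

\subsection{A quantitative screening estimate}
Let $\varphi_T(x)=e^T/(x+\ii e^T)$, so that $\partial_T\psi_T=\Im\varphi_T$. We call an even profile \emph{regular} if $\log m$ is a $(1-g)$-Lipschitz function of $t$.

\begin{lemma}\label{scr}
For a finite regular profile,
\[
v_m(\Re\varphi_T)+v_m(\Im\varphi_T)\le Cm(T)^{-1/2}.
\]
Moreover, if $m_j\ge\lambda_j\cosh^{g-1}t$ with $\lambda_j\to\infty$, then $v_{m_j}(\psi)\to0$ for every $\psi\in\cH$.
\end{lemma}

\begin{proof}
The real and imaginary parts of the $\varphi_T$ span a dense subspace of $\cH$, so the second claim follows from the first and monotonicity. A regular profile dominates $cm(T)\cosh^{g-1}(t-T)$. By \eqref{sg} it is therefore enough to prove, on the circle with activity $\lambda\ge1$, that
\begin{equation}\label{circ}
1-g\,\bE\Big|\sum_ie_iu_i\Big|^2\le C\lambda^{-1/2}.
\end{equation}
Following \cite{FLS}, we use the Jack polynomials $P_\kappa$, indexed by integers $\kappa_1\ge\dots\ge\kappa_n$. They form an orthogonal basis of the symmetric functions on $\mathbb T^n$ for the weight $\frac1{n!(2\pi)^n}\prod_{i<j}|u_i-u_j|^{2g}$. Let $D$ be the operator with kernel $\prod_{i,j}(1-u_i\bar u'_j)^{-g}$, and put $s_i=\kappa_i+g(n-i)$. By the Cauchy identity and the norm formula \cite[VI.10]{Ma}, $D$ is diagonal in this basis. Its eigenvalue is $\prod_i\frac{\Gamma(s_i+g)}{\Gamma(g)\Gamma(s_i+1)}$ if $\kappa_n\ge0$, and zero otherwise. Hence
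\[
Z_\lambda=\sum_n(2\pi\lambda)^{2n}\|D\|^2_{HS}=\sum_n\sum_{\kappa:\,\kappa_n\ge0}\prod_iw(s_i),\qquad w(s)=\Big(\frac{2\pi\lambda\Gamma(s+g)}{\Gamma(g)\Gamma(s+1)}\Big)^2.
\]
We regard the summands as the weights of a random pair $(n,\kappa)$, and let $J$ be the number of zero parts of $\kappa$.

Replacing $D$ by its commutator with multiplication by $\sum u_i$ gives $Z_\lambda\bE|\sum e_iu_i|^2$. For a lower bound, keep only the matrix elements between $\kappa$ with $\kappa_n=0$ and $(\kappa_1,\dots,\kappa_{n-1},-1)$. By the Pieri rule \cite[VI.6]{Ma}, the squared matrix element of $\sum u_i$ between the corresponding normalized vectors is
\[
\prod_{j<n}\frac{(s_j+g)(s_j+1-g)}{s_j(s_j+1)}\ge\frac J{1-g+gJ}.
\]
Indeed, all the factors are at least one, and those with $\kappa_j=0$ telescope. The left side of \eqref{circ} is thus at most the mean of $(1-g)/(1-g+gJ)$.

Let $\Theta(s)$ be the above sum with $w$ replaced by $w(s+\cdot)$. It is decreasing, and $\Theta(s)=\Theta(s+1)+w(s)\Theta(s+g)$. Given $J\ge j$, the probability that $J=j$ is
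\[
\Theta(gj+1)/\Theta(gj)\le1/w(gj)\le C(1+j)^2\lambda^{-2}.
\]
So $J\le\sqrt\lambda$ has probability $O(\lambda^{-1/2})$, and \eqref{circ} follows.
\end{proof}

\subsection{The neighborhood of a charge}\label{ss:uv}
Fix distinct points $z_1,\dots,z_r\in\R\cup\{\infty\}$. The M\"obius rotation about $\ii$ which sends $z_l$ to $0$ defines a coordinate $t_l$, in which the profile becomes $m_l$. Fix a smooth function $\omega$ with $-1\le\omega'\le0$, with $\omega=0$ on $[0,\infty)$ and $\omega'=-1$ on $(-\infty,-1]$. Given $a_l>0$, $|\alpha_l|<g+a_l$ and sufficiently negative $T_l$, set
\[
\psi=\psi^\infty=\sum_l\alpha_l\psi_0(t_l),\qquad\psi^N=\psi+\sum_l\alpha_l\,\omega(t_l-T_l+N),\qquad\Delta_l=\Delta(\alpha_l).
\]
For finite $N\ge0$ the regularized potential $\psi^N$ belongs to $\cH$.

\begin{lemma}\label{uv}
Assume that $m_l\le C_0e^{a_l(t_l-T_l)}$ on $I_l=\{t_l<T_l\}$ for each $l$. Then for $0\le N\le\infty$,
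\begin{gather}
\bE_m\Big[e^{\nu(\psi^N)}\prod_l\prod_{x_i\in I_l}2e^{c(T_l-t_l(x_i))}\Big]\le Ce^{-\sum\Delta_lT_l},\label{uv1}\\
|\cZ_m(\psi)-\cZ_m(\psi^N)|\le Ce^{-cN}e^{-\sum\Delta_lT_l}.\label{uv2}
\end{gather}
The constants do not depend on $m$, $N$, $T_l$, and are locally uniform in $(a_l,\alpha_l)$.
\end{lemma}

\begin{proof}
The bound \eqref{uv2} follows from \eqref{uv1}, because the product in \eqref{uv1} exceeds $e^{cN}$ whenever $\nu(\psi)\ne\nu(\psi^N)$.

View $Y$ as the trace of a Neumann free field in the half-plane. By the Markov property it is the sum of independent fields: one in each half-disc over $I_l$, vanishing on the semicircle, and a field $Y^1$ which is harmonic in these half-discs. Let $\bar Y$ be the average of $Y$ on a small circle around $\ii$, and let $U=\sum_l\frac{\alpha_l}{2g}(\bar Y-Y^1(z_l))$. Then $\frac12\mathrm{Var}\,U=-\sum\Delta_lT_l+O(1)$ and, modulo constants,
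\[
\Cov(U,Y^1(\cdot))=\psi-\sum_l\alpha_l(t_l-T_l)1_{I_l}.
\]
In the Sine-Gordon representation of \eqref{uv1}, we represent this part of $\psi^N$ by the factor ${:}e^{-\ii U}{:}$, whose modulus is at most $Ce^{-\sum\Delta_lT_l}$. We put all remaining factors into the activities on the $I_l$, and we condition on $Y^1$ and $\vartheta$. It suffices to bound the conditional partition function of each $I_l$ from above in the numerator and from below in the denominator.

Drop the index $l$ and dilate so that $I=(-1,1)$. The inner field has covariance
\[
2g\log\frac{|1-xx'|}{|x-x'|}=2g\min(|t|,|t'|)+2g\sum_{k\ge1}\mathrm{sgn}(xx')^k\,\frac{e^{-k|t-t'|}-e^{k(t+t')}}k ,
\]
and ${:}e^{\pm\ii Y^1(x)}{:}$ has modulus $(1-x^2)^{-g}$. The lower bound follows from Jensen's inequality. For the upper bound, expand in particles and take absolute values. Let $E(t)$ be the total charge below level $t$. The first term of the covariance, the factors $|x_i|^g$ in $\mu\,dx=m|x|^gdt$, and the potential together contribute at most
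\[
\exp\int_{-\infty}^0\big(|\alpha||E|-gE^2\big)dt\le\prod_ie^{(|\alpha|-g)_+|t_i|},
\]
because $E$ is an integer. We are left with $\mathbb E\exp(2\int\varrho\,{:}\cos Y^\perp{:}\,dt)$, where the integral runs over both signs of $x$, the covariance of $Y^\perp$ is the series above, and
\[
\varrho=2C_0\,e^{(a-c-(|\alpha|-g)_+)t}(1-e^{2t})^{-g}\in L^1\cap L^2(-\infty,0)
\]
for small $c$. We finish with the martingale bound of \cite{LRV} at first order. Each term of the series is a covariance. Switch these terms on one after the other in continuous time. Then $\int\varrho\,{:}\cos Y^\perp{:}$ is the limit of a continuous martingale with bracket at most $C\|\varrho\|_2^2\sum_kk^{2g-2}<\infty$. Its exponential moments are therefore bounded.
\end{proof}

\section{The infinite volume limit}\label{s:inf}

\subsection{Statements}
For a profile $m$ which grows at $+\infty$, let $\chi_m$ be the supremum of $\chi_{m'}$ over finite $m'\le m$, and define $\cZ_m$ on $\cH$ by \eqref{sg}. If $m_j\le m$ and $m_j\to m$ pointwise, then $\chi_{m_j}\to\chi_m$, by monotonicity and dominated convergence. Put $\psi_{T,N}=\psi_T+\omega(\cdot+N)$. After a dilation, Lemma \ref{uv} gives, for finite $m\le e^{at}$ and large $T$,
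\begin{equation}\label{uv3}
\cZ_m(\alpha\psi_T)\le Ce^{\Delta T},\qquad|\cZ_m(\alpha\psi_T)-\cZ_m(\alpha\psi_{T,N})|\le Ce^{\Delta T-cN}.
\end{equation}
So $\cZ_m(\alpha\psi_T)$ is defined by approximation for all $m\le e^{at}$, and satisfies \eqref{uv3}. We write $\chi^a$ and $\cZ^a$ when $m=e^{at}$. The inner limit in \eqref{defG} is $(2e^{-T})^\Delta\cZ^a(\alpha\psi_T)$.

\begin{proposition}\label{exist}
The limit \eqref{defG} exists, with error $O(e^{-cT})$. The function $G_a$ is even and nonnegative, $G_a(0)=1$, and $G_a$ is holomorphic near $(-g-a,g+a)$. The neighborhoods and bounds are locally uniform in $a\in(0,1-g]$.
\end{proposition}

\begin{proposition}\label{fact}
In the setting of Section \ref{ss:uv}, assume that each $m_l$ is regular and that $m_l\le\kappa_le^{a_lt_l}$, with asymptotic equality as $t_l\to-\infty$. Let $d_{ll'}$ be the distance between the images of $z_l$ and $z_{l'}$ under $x\mapsto\frac{x-\ii}{x+\ii}$. Then
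\[
\lim_{\lambda\to\infty}\cZ_{\lambda m}(\psi)\prod_l(\kappa_l\lambda)^{-\Delta_l/a_l}=\prod_{l<l'}d_{ll'}^{-\alpha_l\alpha_{l'}/(2g)}\prod_l2^{-\Delta_l}G_{a_l}(\alpha_l).
\]
\end{proposition}

\begin{proposition}\label{cont}
If $G_a=G^*_a$ for a dense set of $a\in(0,g)$, then $G_a=G_a^*$ for all $a\in(0,1-g]$.
\end{proposition}

The last two statements rely on the fact that a distant change of activity has little influence. Let $\sigma_S=x^2/(x^2+e^{2S})$.

\begin{lemma}\label{ward}
Let $\bar m$ be even, with $\bar m(0)=1$ and $a/2\le(\log\bar m)'\le1-g$. For $0\le N\le T\le S$ and $M\ge0$,
\[
0\le\chi_{\bar m(1+M\sigma_S)}(\alpha\psi_{T,N})-\chi_{\bar m}(\alpha\psi_{T,N})\le CMe^{CT-cS}.
\]
\end{lemma}

\subsection{Proof of Lemma \ref{ward}}
Let $\psi=\alpha\psi_{T,N}$ and $m=\bar m(1+M\sigma_S)(1+e^{2(t-L)})^{-\theta}$, with $2\theta=1-g+a/2$ and $L\ge S$. The linear form
\[
\iota(f)=e^{-\|\psi\|^2/2}\,\Cov_m\big(e^{\nu(\psi)},|\nu|(f)\big)
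\]
is the derivative of $\chi_m(\psi)$ when $\log m$ moves in the direction $f$, so it is positive. We have $\partial_M\chi_m\le\iota(\sigma_S)$ and $\partial_L\chi_m=2\theta\iota(\sigma_L)$.

Integrate by parts along the vector field $\sigma_S\partial_t=x\sigma_S\partial_x$, acting on all particles. Since
\[
\frac{x\sigma_S(x)-y\sigma_S(y)}{x-y}=1+\Re\big(\varphi_S(x)\varphi_S(y)\big),
\]
we obtain, with primes denoting $t$-derivatives,
\[
\iota\big((1-g)\sigma_S'+\sigma_S(\log m)'\big)=-e^{-\|\psi\|^2/2}\Big(g\,\Cov_m\big(e^{\nu(\psi)},\Re(\nu(\varphi_S)^2)\big)+\bE_m\big[e^{\nu(\psi)}\nu(\sigma_S\psi')\big]\Big).
\]
Differentiating \eqref{sg} gives, for real $\phi\in\cH$,
\begin{align*}
e^{-\|\psi\|^2/2}\big|\Cov_m(e^{\nu(\psi)},\nu(\phi)^2)\big|&\le(\psi,\phi)^2+2v_m(\phi),\\
e^{-\|\psi\|^2/2}\big|\bE_m[e^{\nu(\psi)}\nu(\phi)]\big|&\le(1+\|\psi\|)\|\phi\|.
\end{align*}
Here $\|\psi\|^2\le C(1+T)$ and $\|\sigma_S\psi'\|\le Ce^{T-S}$ by \eqref{H1}, while $|(\psi,\varphi_S)|\le Ce^{-S}\int|\psi|dx\le Ce^{T-S}$. By Lemma \ref{scr} at $M=0$ and monotonicity, the variances of $\Re\varphi_S$ and $\Im\varphi_S$ are $O(e^{-aS/4})$. The argument of $\iota$ is at least $\frac a2\sigma_S-2\theta\sigma_L$, so
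\[
\tfrac a2\,\partial_M\chi_m\le\partial_L\chi_m+Ce^{CT-cS}.
\]
Integrate in $M$ and over $L\in[L_0,L_0+1]$, and let $L_0\to\infty$. The term $\partial_L\chi_m$ disappears, because $\chi_m$ is bounded and increasing in $L$. \qed

\subsection{Proof of Proposition \ref{exist}}
For $\psi\in\cH$ extended harmonically, $(\psi,\partial_T\psi_T)=\frac1{2g}\partial_T[\psi(\ii e^T)]$. Hence $\frac12\partial_T\|\alpha\psi_{T,N}\|^2=\Delta+O(e^{-T})$, and $\frac12\|\alpha\psi_{T,N}\|^2\le\Delta T+C(1+N)$. By Lemma \ref{scr}, $\chi^a(\alpha\psi_{T,N})$ varies by $O(e^{-aT/4})$ when $T$ varies by at most one. By \eqref{uv3}, the quantity $\Gamma_T(\alpha)=e^{-\Delta T}\cZ^a(\alpha\psi_T)$ then varies by $O(e^{CN-aT/4}+e^{-cN})$. Taking $N$ to be a small multiple of $T$ proves exponential convergence. Evenness follows by reversing all charges.

By Vitali's theorem, $\Gamma_T$ is holomorphic for $|\Re\alpha|<g+a$. Taking absolute values in $\bE_m$ gives $|\Gamma_T(\alpha)|\le Ce^{T(\Im\alpha)^2/(4g)}$. So $\Gamma_{T+1}-\Gamma_T$ is locally $O(e^{CT})$, and is $O(e^{-cT})$ on the real axis. By the two-constants theorem it is exponentially small in a fixed complex neighborhood of each compact subinterval. All the estimates are locally uniform in $a$. \qed

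\subsection{Proof of Proposition \ref{fact}}
Take $T_l=-a_l^{-1}\log(\kappa_l\lambda)$, fix $T\ge N$, and let $\phi_l=\alpha_l\psi_{T,N}(t_l-T_l)$. In the coordinate $t_l-T_l$, the profile $\lambda m_l$ converges to $e^{a_lt}$ from below. Thus $\chi_{\lambda m}(\phi_l)\to\chi^{a_l}(\alpha_l\psi_{T,N})$.

Let $m'=\lambda m\,(1+\sigma_0(t_1)\log\lambda)$. Lemma \ref{ward}, with $S=-T_1$ and $M=\log\lambda$, shows that $\chi_{m'}(\phi_1)$ has the same limit as $\chi_{\lambda m}(\phi_1)$. For $l\ge2$, we have $m'_l\ge c(\log\lambda)e^{a_l(t_l-T_l)}$ in a fixed neighborhood of $z_l$, and $m'_l\ge c\lambda e^{-(1-g)t_l}$ outside it. So $m'_l\ge c(\log\lambda)\cosh^{g-1}(t_l-T_l)$, and $v_{m'}(\phi_l)\to0$ by Lemma \ref{scr}. Lemma \ref{mix} and induction give
\[
\chi_{\lambda m}\Big(\sum_l\phi_l\Big)\to\prod_l\chi^{a_l}(\alpha_l\psi_{T,N}).
\]
By Lemma \ref{scr}, $v_{\lambda m}(\psi^N-\sum\phi_l)\le Ce^{-cT}$. Letting $T\to\infty$, we get $\chi_{\lambda m}(\psi^N)=\prod_l\chi^{a_l}(\alpha_l\psi_{-T_l,N})+o(1)$. Also
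\[
\tfrac12\|\psi^N\|^2=\sum_l\tfrac12\|\alpha_l\psi_{-T_l,N}\|^2-\sum_{l<l'}\frac{\alpha_l\alpha_{l'}}{2g}\log d_{ll'}+o(1).
\]
We conclude by \eqref{sg}, letting $N\to\infty$ with the help of \eqref{uv2} and \eqref{uv3}. \qed

\subsection{Proof of Proposition \ref{cont}}
By analyticity in $\alpha$, we may assume that $|\alpha|$ is small. The profiles $\bar m_S=\min(e^{at},e^{a(S+t)/2})$ satisfy $\bar m_{S+1}\le\bar m_S(1+C\sigma_S)$. Summing the bound of Lemma \ref{ward} with $N=T$, and using \eqref{uv3} and Proposition \ref{exist}, we find a constant $K\ge1$ such that
\begin{equation}\label{rate}
(2e^{-T})^\Delta\cZ_m(\alpha\psi_T)=G_a(\alpha)+O(e^{-cT})\quad\text{whenever }\bar m_{KT}\le m\le e^{at}.
\end{equation}
We construct such profiles by stretching a fixed one, so that the dependence on $a$ is holomorphic.

Fix $a_0$ and let $a$ be complex, with $|a-a_0|<\delta$ and $\delta$ small. Put $S=3KT$ and $\varkappa=a_0/a$. Let $\varrho_S$ be a standard smooth cutoff, equal to $1$ on $[0,S]$ and to $0$ outside $[-1,S+1]$. Define $h$ by $h'=1+(\varkappa-1)\varrho_S$ and $e^{ah(0)}\varkappa^{1-g}=1$. For real $a\ge a_0$ define $m$ by
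\[
m(h(t))=e^{ah(t)}\quad(t\le S),\qquad m(h(t))=e^{a_0t}h'(t)^{g-1}\quad(t\ge0).
\]
The two definitions agree on $[0,S]$, and $\bar m_{h(S)}\le m\le e^{at}$. So \eqref{rate} applies with $h(T)$ in place of $T$. The change of variables $t\mapsto h(t)$ gives $\cZ_m(\alpha\psi_{h(T)})=\mathcal N_T(\alpha,a)/\mathcal N_T(0,a)$, where
\begin{equation}\label{NT}
\mathcal N_T(\alpha,a)=\lim_{L\to\infty}\bE_{e^{a_0t}1_{t<L}}\exp\Big(Q+|\nu|(\varpi)+\alpha\nu(\psi_{h(T)}\circ h)\Big).
\end{equation}
Here $\varpi=(ah-a_0t+(1-g)\log h')1_{t<0}$, and $Q=g\iint(k_0+\mathrm{sgn}(xx')k_1)\,d\nu\,d\nu$ with
\[
k_0=\frac12\log\frac{\sinh(h(t)-h(t'))}{\sinh(t-t')},\qquad k_1=\frac12\log\frac{\tanh\frac12(h(t)-h(t'))}{\tanh\frac12(t-t')}.
\]
The expectations in \eqref{NT} are holomorphic in $a$. We bound them uniformly in $L$, and the limit is taken along a subsequence given by Montel's theorem.

The kernels $\partial_t\partial_{t'}k_0$ and $k_1$, and each of their derivatives, are bounded by $C\delta\exp(-\frac12|t-t'|-\frac14\mathrm{dist}(t,[0,S]))$. Localize them by a partition of unity and expand in Fourier series. This gives
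\[
|Q|\le C\delta\sum_{j\in\mathbb Z,\,n\ge1}e^{-\mathrm{dist}(j,[0,S])/4}\,n^{-6}\Big[\nu\Big(\int_t^\infty f_{j,n}\Big)^2+\nu\big(\mathrm{sgn}(x)f_{j,n}\big)^2\Big],
\]
with $f_{j,n}$ supported in $[j-1,j+1]$ and $\|f_{j,n}\|_{H^1}\le Cn$. So $|Q|\le\delta\sum_i\nu(\phi_i)^2$, where by \eqref{H1} the Gram matrix $\mathsf G$ of the $\phi_i$ has norm at most $C$ and trace at most $CT$. Linearizing the squares with Gaussian variables and using \eqref{sg}, we get
\[
\bE e^{4|Q|}\le\det(1-8\delta\mathsf G)^{-1/2}\le e^{C\delta T}.
\]
Next, $|\varpi|\le C\delta(1+|t|)$, so $\bE e^{4|\nu|(|\varpi|)}\le C$ by \eqref{uv1}. By \eqref{uv3}, $\bE e^{4\alpha\nu(\psi_T)}\le Ce^{16\Delta T}$. Finally $\|\psi_{h(T)}\circ h-\psi_T\|^2\le C(1+\delta^2T)$ by \eqref{H1}. H\"older's and Jensen's inequalities now give
\[
|\mathcal N_T(\alpha,a)|\le Ce^{\varepsilon T},\qquad\mathcal N_T(0,a)\ge ce^{-\varepsilon T}\ \text{ for real }a,\qquad\varepsilon=C(\delta+\alpha^2).
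\]

Suppose that $G_a=G^*_a$ on a dense subset of $[a_0,a_0+\delta/4]$. After increasing the constant in $\varepsilon$, the holomorphic function
\[
\mathcal N_T(\alpha,a)-(e^{h(T)}/2)^\Delta G^*_a(\alpha)\,\mathcal N_T(0,a)
\]
is $O(e^{\varepsilon T})$ on the disc, and by \eqref{rate} it is $O(e^{(\varepsilon-c)T})$ on that interval. By the two-constants theorem it is $O(e^{(\varepsilon-c')T})$ for $|a-a_0|\le\delta/2$, where $c'>0$ does not depend on $\delta$. Choose $\delta$ and $|\alpha|$ so small that $2\varepsilon<c'$. Dividing by $e^{\Delta h(T)}\mathcal N_T(0,a)$ and using \eqref{rate} again, we obtain $G_a(\alpha)=G^*_a(\alpha)$ for $a_0\le a\le\min(a_0+\delta/2,1-g)$. The choice of $\delta$ is locally uniform in $a_0$, so the argument can be iterated. \qed

\section{An exact formula for two charges}\label{s:exact}

\subsection{The dual gas}
For $a,b\in(0,g)$ and $|p|<g$, put the charge $\alpha=a-p$ at $0$ and the charge $\alpha=b+p$ at $\infty$:
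\[
Z_{a,b}(p)=Z\Big(\lambda e^{at}(1+e^{2t})^{-(a+b)/2},\ (a-p)\psi_0(t)+(b+p)\psi_0(-t)\Big).
\]
With this choice, positive particles see the profile $\lambda e^{(2a-p)t}(1+e^{2t})^{-(a+b)}$ and negative particles see the pure exponential $\lambda e^{pt}$. Define
\[
V(k)=\log|\Gamma(\ii k)\Gamma(g+\ii k)|^2,\qquad V^\times(k)=-\log|\Gamma(a+\ii k)\Gamma(b+\ii k)|^2,\qquad\Lambda=\log\frac\lambda{\Gamma(g)}.
\]
For a pair of functions $\ell=(\ell_1,\ell_2)$, the \emph{dual gas} has partition function
\begin{multline*}
\Xi(\ell)=\sum_{n\ge0}\frac1{n!^2}\Big(\frac{e^\Lambda}{2\pi\Gamma(g)}\Big)^{2n}\int_{\R^{2n}}\exp\Big(\sum_i\big[\ell_1(k_i)+\ell_2(l_i)\big]\\-\sum_{i<j}\big[V(k_i-k_j)+V(l_i-l_j)\big]-\sum_{i,j}V^\times(k_i-l_j)\Big)dk\,dl .
\end{multline*}

\begin{proposition}\label{exact}
We have $Z_{a,b}(p)=Z_{a,b}(-p)$. If $a+b=g$, then $Z_{a,b}(p)=\Xi(\ell^p)$, where
\[
e^{\ell^p_1(k)}=2\cosh(\pi k)\,\big|\Gamma(\tfrac{g+p}2+\ii k)\Gamma(\tfrac{g-p}2+\ii k)\big|^2,\qquad e^{\ell_2^p(k)}=2\cosh(\pi k).
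\]
\end{proposition}

\subsection{The Heckman--Opdam transform}
Fix $n$. Write $k_{ij}=k_i-k_j$ and
\[
d\mathsf m(t)=\frac1{n!}\prod_{i<j}\Big|2\sinh\frac{t_i-t_j}2\Big|^{2g}dt,\qquad d\hat{\mathsf m}(k)=\frac1{n!(2\pi)^n}\prod_{i<j}e^{-V(k_{ij})}dk .
\]
Let $F_k(t)$ be the Heckman--Opdam function of $\mathfrak{gl}_n$ with multiplicity $g$ and spectral parameter $\ii k$, normalized by $F_k(0)=1$. Put $\Psi_k=\prod_{j=1}^n\frac{\Gamma(g)}{\Gamma(jg)}\prod_{i\ne j}\Gamma(g+\ii k_{ij})\,F_k$. We use the following known facts.

\begin{enumerate}
\item[(a)] The kernel $\Psi_k(t)$ defines a unitary map between the symmetric parts of $L^2(\hat{\mathsf m})$ and $L^2(\mathsf m)$ \cite{Op}. For real $k$ we have $|F_k|\le F_0$, and $0<F_0(t)\le C(1+|t|)^Ce^{-\frac g2\sum_{i<j}|t_i-t_j|}$ \cite{Sc}.
\item[(b)] The Baxter operator $Q_p$ on $L^2(\mathsf m)$, with kernel
\[
K_p(t,t')=\prod_ie^{-p(t_i-t_i')/2}\prod_{i,j}\Big(2\cosh\frac{t_i-t'_j}2\Big)^{-g},
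\]
acts on $\Psi_k$ by the scalar $q_p(k)=\prod_j\Gamma(\frac{g+p}2+\ii k_j)\Gamma(\frac{g-p}2-\ii k_j)/\Gamma(g)$ \cite{Ha}.
\item[(c)] If $a+b=g$, then by \cite[Theorem 4.4 and Section 6]{BCDK}
\[
\prod_i\frac{e^{at_i}}{(1+e^{t_i})^g}\,\Psi_k(t)=\Gamma(g)^{-n}\int\prod_{i,j}\Gamma(a+\ii(k_i-l_j))\Gamma(b-\ii(k_i-l_j))\,\Psi_l(t)\,d\hat{\mathsf m}(l).
\]
\item[(d)] Let $\mathsf J$ be the Dunkl--Bessel function of type $A$ and multiplicity $g$, let $\mathsf w(x)=\prod_{i<j}|x_i-x_j|^{2g}$ and $c_n=\int e^{-|x|^2/2}\mathsf w$. The kernel $c_n^{-1}\mathsf J(-\ii y,x)$ is unitary on the symmetric part of $L^2(\R^n,\mathsf w)$ \cite{dJ}. We have $\mathsf J(z+s\mathbf 1,x)=e^{s\sum x_i}\mathsf J(z,x)$, and $|\mathsf J(-z,x)|\le e^{-(\min\Re z_i)\sum x_i}$ for $x\in\R_+^n$. With $\gamma=\frac12(1+g(n-1))$, the transform $\mathcal Lf(z)=c_n^{-1}\int_{\R_+^n}\mathsf J(-z,x)f(x)\mathsf w(x)dx$ satisfies \cite{BR}
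\[
\mathcal L\Big[\prod_ix_i^{-\gamma}F_k(\log x)\Big](z)=\prod_j\frac{\Gamma(\frac12+\ii k_j)}{\sqrt{2\pi}}\,\prod_iz_i^{-\gamma}F_k(-\log z).
\]
\end{enumerate}

The references state some of these identities in smaller parameter ranges. Identity (b) extends from imaginary $p$, identity (d) from large $\Re(\ii k_j)$, and identity (c) from $a=b$, by analytic continuation in $p$ or in a common shift of the $k_j$. The bound in (a) and Stirling's formula give absolute convergence. Schur's test with $F_0$ shows that the operators in (b) and (d) are bounded on $L^2$.

Identity (c) is proved in \cite{BCDK} for $g>1$. For every $g>0$ both sides are real analytic in $t$ and can be differentiated under the integral, by the estimates of \cite[Section 6]{Op}. The Taylor coefficients of $F_k$ at $t=0$ are polynomials in $k$ whose coefficients are rational in $g$, without poles for $g>0$ \cite{OO}. Each Taylor coefficient of (c) is therefore an identity between analytic functions of $g>0$, and (c) holds for all $g>0$.

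\subsection{Proof of Proposition \ref{exact}}
Let $H$ be the space of the functions $\prod z_i^\gamma\mathcal Lf(z)$, with $f$ symmetric in $L^2(\R_+^n,\mathsf w)$. In the variables $\zeta_i=\log z_i$, they are holomorphic for $|\Im\zeta_i|<\pi/2$. We give $H$ the $L^2$ norm of the boundary values on $(\R\pm\ii\pi/2)^n$, for the measure defined by the same formula as $\mathsf m$. By (d), $H$ is a Hilbert space with continuous point evaluations. Let $\mathsf T$ be the spectral multiplier $\prod_j2\cosh\pi k_j$. Since $|\Gamma(\frac12+\ii k)|^2=\pi/\cosh\pi k$, (d) also shows that restriction to real $\zeta$ identifies $H$ with the domain of $\mathsf T^{1/2}$, and
\begin{equation}\label{hardy}
\|f\|_H=\|\mathsf T^{1/2}f\|_{L^2(\mathsf m)}.
\end{equation}

We claim that multiplication by $\mathsf C=\prod_i\mathsf c(z_i)$, where $\mathsf c(z)=z^a(1+z)^{-(a+b)}$, preserves $H$. For real $s$, multiplication by $\prod z_i^{\ii s}$ shifts all the $k_j$ by $s$, so it preserves $H$ by \eqref{hardy}. The range of $\mathcal L$ is invariant under $z\mapsto z+\ii y\mathbf 1$, so $\prod(z_i-\ii y)^{\ii s}$ preserves $H$ as well. The function $\mathsf c$ is bounded and outer in $\Re z>0$. Approximating $\log|\mathsf c|$ on the boundary by step functions, we see that $\mathsf c$ is a bounded pointwise limit of constants times finite products of functions $(z-\ii y)^{\ii s}$. The claim follows by weak compactness.

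By (b) and \eqref{hardy}, $K_p(\zeta,\bar\zeta')$ is the reproducing kernel of the multiplier $\mathsf TQ_p$ on $H$. This operator is normal, and it is bounded by Stirling's formula. So $\mathsf C(\zeta)K_p(\zeta,\bar\zeta')$ is the reproducing kernel of $\mathsf C\mathsf TQ_p$. Its boundary value is also the integral kernel of this operator. Indeed, pair it with compactly supported test functions on $\Re z_i=\Re z_i'=\delta$ and let $\delta\to0$; dominated convergence applies because $|z_i+\bar z'_j|\ge|\Im(z_i-z_j')|$.

Identify $x=\pm e^t$ with $\zeta=t\pm\ii\pi/2$. Then $|x-x'|=|xx'|^{1/2}|2\sinh\frac{\zeta-\zeta'}2|=|xx'|^{1/2}|2\cosh\frac{\zeta-\bar\zeta'}2|$. The term of $Z_{a,b}(p)$ with $n$ particles of each sign is therefore
\[
\lambda^{2n}\|\mathsf C\mathsf TQ_p\|^2_{HS(H)}.
\]
It depends on $p$ only through $|q_p|=|q_{-p}|$, which proves the first claim. By \eqref{hardy} it equals $\lambda^{2n}\|\mathsf T^{1/2}\mathsf C\mathsf T^{1/2}Q_p\|^2_{HS(L^2(\mathsf m))}$. When $a+b=g$, evaluating this norm with (a), (b) and (c) gives the $n$-th term of $\Xi(\ell^p)$. \qed

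\section{A strong Szeg\H o theorem for the dual gas}\label{s:szego}

\subsection{Statements}
In this section $a+b=g$, $\ell=\ell^0$ and $\Lambda\to\infty$. For a pair $f=(f_1,f_2)$ we write $f_\pm=(f_1\pm f_2)/2$. Let
\[
A=V+V^\times,\qquad W=(V^\times)'',\qquad V_\pm=\tfrac12(V\pm V^\times),\qquad\Omega=-V_-''.
\]
Put $\hat f(\tau)=\int f(x)e^{-\ii\tau x}dx$ and $d(\tau)=1/(\tau(1-e^{-\tau}))$. The Fourier transform of $\log|\Gamma(c+\ii x)|^2$ equals $2\pi d(\tau)e^{-c\tau}$ for $\tau>0$. Hence, for $\tau>0$,
\begin{equation}\label{symb}
\hat V_\pm=\pi d(\tau)(1\mp e^{-a\tau})(1\mp e^{-b\tau}),\qquad\hat W=2\pi\tau^2d(\tau)(e^{-a\tau}+e^{-b\tau}).
\end{equation}
The even functions $\hat A=2\hat V_+$, $\hat W$ and $\hat\Omega=\tau^2\hat V_-$ are smooth and positive on $[0,\infty)$, and $\hat A(0)=2\pi ab$.

Let $\cT$ be the space of smooth functions which are $O(x^{-2})$ together with all their derivatives. We have $W\in\cT$, and $A$ has the same decay and is smooth except for the singularity $-2\log|x|$. The inverse convolution operators $V_+^{-1}$ and $\Omega^{-1}$ map $\cT$ to itself. We call $f$ \emph{admissible} if $f_+\in\cT$ and $f_-'\in\cT$. Its \emph{size} is a number $K\ge2$ which bounds a fixed, sufficiently large number of the seminorms of these two functions. Define
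\[
\cB(f,u)=\int(V_+^{-1}f_+)\,u_++\int(\Omega^{-1}f_-')\,u_-' .
\]

\begin{proposition}\label{szego}
For every real admissible $f$,
\[
\cR(f):=\frac{\Xi(\ell+f)}{\Xi(\ell)}\exp\Big(-\cB(f,\Lambda+\ell)-\tfrac12\cB(f,f)\Big)\longrightarrow1 .
\]
\end{proposition}

The proof uses two lemmas on the gas with weight $\tilde\ell=\ell+\tilde f$, where $\tilde f$ is real, admissible and of size $K$. This gas is well defined, since $\tilde f$ is bounded and $\Xi(\ell)<\infty$ for every $\Lambda$. We write $\bE$ for its expectation. Let $n_1,n_2$ be the counting measures of the two species, and put
\begin{gather*}
E(x)=(n_1-n_2)((-\infty,x]),\qquad\rho=\Lambda/\hat A(0),\qquad\bar n_j=n_j-\rho\,dx,\\
\Phi_j=V*n_j+V^\times*n_{3-j}-\Lambda-\tilde\ell_j,\qquad L_x=\log(2+|x|).
\end{gather*}
Then $\Phi_+=V_+*(\bar n_1+\bar n_2)-\tilde\ell_+$ and $\Phi_-'=-\Omega*E-\tilde\ell_-'$. Consequently
\begin{equation}\label{nf}
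n(f):=n_1(f_1)+n_2(f_2)=\cB(f,\Lambda+\tilde\ell)+\cB(f,\Phi).
\end{equation}

\begin{lemma}\label{local}
There is a random variable $S$, with $\bE S^q\le C_q(K+\log\Lambda)^q$ for all $q\ge1$, such that for every $x\in\mathbb Z$,
\[
\inf_{\mathsf k\in\R}\int_{x-1}^{x+1}\big(|\Phi_+|+|\Phi_--\mathsf k|\big)\le S^2L_x^2 .
\]
\end{lemma}

\begin{lemma}\label{loop}
If $f$ is admissible of size $K$, then $|\bE\cB(f,\Phi)|\le(K\log\Lambda)^C$. If in addition $\int f_+=0$, then $|\bE\cB(f,\Phi)|\le(K\log\Lambda)^C/\Lambda$.
\end{lemma}

\subsection{Proof of Lemma \ref{local} (the local law)}

\subsubsection{One-sided bounds on the potential}
Translate $x$ to the origin and write $L=L_x$. Let $\Phi_j^i$ be the potential with the particle $y_i$ of species $j$ removed. Put $\gamma(y)=e^{-7|y|}$, $M=1+(n_1+n_2)(\gamma)$, and
\[
I_j=\int\gamma^2e^{-\Phi_j},\qquad J_j=\sum_i\gamma(y_i)^2e^{\Phi_j^i(y_i)}.
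\]
Inserting a pair $(k,l)$ multiplies the density of a configuration by a constant times $e^{-\Phi_1(k)-\Phi_2(l)-V^\times(k-l)}$. The changes of variables which insert a pair, remove a pair, and move one particle give respectively
\begin{gather*}
\bE\Big[M^{-2}\iint\gamma(k)\gamma(l)e^{-\Phi_1(k)-\Phi_2(l)-V^\times(k-l)}\Big]\le C\bE\big[M^{-2}n_1(\gamma)n_2(\gamma)\big]\le C,\\
\bE\sum_{i,i'}\gamma(k_i)\gamma(l_{i'})e^{\Phi^i_1(k_i)+\Phi^{i'}_2(l_{i'})-V^\times(k_i-l_{i'})}=C\Big(\int\gamma\Big)^2,\\
\bE\Big[M^{-1}\sum_i\int\gamma(y_i)\gamma(y)e^{\Phi_j^i(y_i)-\Phi^i_j(y)}dy\Big]\le C\bE\big[M^{-1}n_j(\gamma)\big]\le C .
\end{gather*}
Both $V^\times(y)$ and $-V(y)$ are at most $C+7|y|$. Therefore
\[
e^{\xi_x}:=1+I_1I_2/M^2+J_1J_2+(I_1J_1+I_2J_2)/M
\]
has bounded expectation, and $\xi=\sup_{x\in\mathbb Z}(\xi_x-2L_x)_+$ satisfies $\bE e^\xi\le C$. Moreover $\max(I_1,J_2)\max(I_2,J_1)\le M^2e^{\xi_x}$. So there is a number $\mathsf k$ such that $I_1e^{\mathsf k}$, $J_2e^{\mathsf k}$, $I_2e^{-\mathsf k}$ and $J_1e^{-\mathsf k}$ are all at most $Me^{\xi_x}$.

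Let $N=\sup_y(n_1+n_2)([y,y+1])/L_y$, computed before the translation. It is finite almost surely. Put $s_*=K+\xi+\log(\Lambda+N)$ and $s=Cs_*L$, and define
\[
D=-V^\times*(n_1-n_2)-\tilde\ell_-(0)-\mathsf k,\qquad U_1=A*\bar n_1+D,\qquad U_2=A*\bar n_2-D.
\]
Since $|\tilde\ell_j'|\le CK$ and $|\tilde\ell_+(0)|\le CKL$, the functions $U_1,U_2$ differ from $\Phi_1-\mathsf k$, $\Phi_2+\mathsf k$ by $O(KL(1+|y|))$. Hence
\begin{equation}\label{oneside}
U^i_j(y_i)\le s(1+|y_i|)\ \text{ at every particle},\qquad\int e^{-U_j(y)-s(1+|y|)}dy\le1 .
\end{equation}

\subsubsection{The energy estimate}
Let $\theta(y)=(1+y^2/R^2)^{-5/8}$ and $h=\theta^2$, where $R$ is a large constant. Put
\[
u_j=\theta\bar n_j,\qquad v=\theta E,\qquad\cE=\|u_1\|_{H^{-1}}^2+\|u_2\|_{H^{-1}}^2+\|v\|_2^2,\qquad\bar N=\rho+NL.
\]
Multiply the first bound of \eqref{oneside} by $h(y_i)$ and sum over all particles. Since $D'=-W*E$, this gives
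\begin{equation}\label{energy}
\rho\int h(U_1+U_2)+\sum_j\iint_{y\ne y'}h(y)A(y-y')\,d\bar n_jd\bar n_j+\int hE\,(W*E)-\int h'ED\le Cs\bar N.
\end{equation}
We bound the terms on the left from below. By \eqref{oneside}, the negative part $U_j^-$ is at most $s(1+|y|)$ plus a function bounded in $L^1\cap L^2$. So the first term is at least $\rho\int h(|U_1|+|U_2|)-Cs\rho$.

We claim that the kernels
\[
\frac{(\theta(y)-\theta(y'))^2}{\theta(y)\theta(y')}A(y-y')\quad\text{and}\quad\Big(\frac{\theta(y)}{\theta(y')}-1\Big)A(y-y')
\]
tend to zero as $R\to\infty$, in $H^1\otimes H^1$ and in $L^2\otimes H^1$ respectively. Near the diagonal the prefactors are $O(|y-y'|^2/(R+|y|)^2)$ and $O(|y-y'|/(R+|y|))$, which tames the logarithm. Far from the diagonal they are $O((|y-y'|/(R+\min(|y|,|y'|)))^{5/4})$, and $A$ decays quadratically. Integrating the squares of these bounds, and of the analogous bounds for the derivatives, proves the claim. It also holds with $W$ in place of $A$. Thus, up to $o_R(1)\cE$, the two middle terms of \eqref{energy} equal
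\[
\sum_j\iint_{y\ne y'}A\,du_jdu_j+\int v\,(W*v),
\]
and we have $\|\theta\,(A*\bar n_j)\|_2\le C\cE^{1/2}$ uniformly in large $R$.

Next we use Onsager's argument. Let $\delta=1/\Lambda$ and $A^\delta=A-\log(1+\delta^2/y^2)\le A$. Then $A^\delta(0)\le C\log\Lambda$, and \eqref{symb} gives $\hat A^\delta\ge ce^{-\delta|\tau|}/(1+|\tau|)$. Also
\[
\frac1{1+\tau^2}\le C\hat A^\delta(\tau)+\frac{C\delta^2}{1+\delta^2\tau^2},
\]
and the last fraction is the transform of $\frac{C\delta}2e^{-|y|/\delta}$. Dropping $A-A^\delta$ between distinct particles, we obtain
\[
\iint_{y\ne y'}A\,du_jdu_j\ge\iint A^\delta du_jdu_j-C\bar N\log\Lambda\ge c\|u_j\|^2_{H^{-1}}-C\bar N\log\Lambda-C\delta\bar N^2.
\]
Since $\hat W\ge c$ on $[-1,1]$ and $v'=u_1-u_2+(\theta'/\theta)v$, we also have
\[
\|v\|_2^2\le C\int v\,(W*v)+C\sum_j\|u_j\|^2_{H^{-1}}.
\]
For the last term of \eqref{energy}, note that $|D|\le\sum_j(|A*\bar n_j|+U_j^-)$ and $|h'|\le Ch/(R+|y|)$. This gives $|\int h'ED|\le C\cE/R+C_Rs\cE^{1/2}$. Fixing $R$ large, we conclude that
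\begin{equation}\label{energy2}
\rho\int h(|U_1|+|U_2|)+\cE\le C\big(s\bar N+s^2+\bar N^2/\Lambda\big).
\end{equation}

The number of particles in $[-1,1]$ is at most $C(\rho+\cE^{1/2})$. Dividing by $L$ and taking the supremum over the center $x$ gives
\[
N\le C\big(\Lambda+s_*+\sqrt{s_*(\Lambda+N)}+N/\sqrt\Lambda\big).
\]
For large $\Lambda$ this implies $N\le C(\Lambda+K+\xi)$, and so $s_*\le C(K+\xi+\log\Lambda)$. Dividing \eqref{energy2} by $\rho$ proves the lemma with $S=Cs_*$. \qed

\subsection{Proof of Lemma \ref{loop}}
The first bound follows from Lemma \ref{local} and a partition of unity. Inverting $V_+$ and $\Omega$ in the same way gives, for $\phi\in\cT$,
\begin{equation}\label{weak}
|\bar n_j(\phi(\cdot-x))|+\Big|\int\phi(\cdot-x)E\Big|\le C_\phi S^2L_x^2 .
\end{equation}
We now use the loop equation, as in \cite{Jo}. Let $\phi$ be smooth and supported in $[x-1,x+1]$. Integrate by parts along $\phi\,\partial$ in the variables of species $1$, and substitute $n_1=\rho\,dx+\bar n_1$. Since $A'(y)\sim-2/y$, the Jacobian supplies exactly the diagonal of the double integral below. We get
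\[
\rho\,\bE\int\phi\,\Phi_1'=-\bE\Big[\frac12\iint(\phi(y)-\phi(y'))A'(y-y')\,d\bar n_1d\bar n_1-\bar n_1\big(\phi\,(W*E+\tilde\ell_1')\big)\Big].
\]
The kernel is smooth, and it decays quadratically together with its derivatives. After localizing and expanding in Fourier series, \eqref{weak} bounds the right side by $(KL_x\log\Lambda)^C$ times a $C^q$ norm of $\phi$. Species $2$ is treated in the same way. Thus
\begin{equation}\label{flat}
\Big|\bE\int\phi\,\Phi'_\pm\Big|\le\|\phi\|_{C^q}(KL_x\log\Lambda)^C/\Lambda .
\end{equation}
Summing over a partition of unity controls the term $\int(\Omega^{-1}f_-')\Phi_-'$. If $\int f_+=0$, then $V_+^{-1}f_+$ has a primitive which is $O(K/(1+|x|))$. Cut this primitive off smoothly at $|x|\sim\Lambda$ and apply \eqref{flat}. The remaining part of $V_+^{-1}f_+$ is $O(Kx^{-2})1_{|x|\ge\Lambda}$, and Lemma \ref{local} bounds its contribution by $(K\log\Lambda)^C/\Lambda$. \qed

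\subsection{Proof of Proposition \ref{szego}}

\subsubsection{Reduction to one parameter}
Let $f^0_1=f^0_2=1/(\pi(1+x^2))$ and $F(s)=\log\cR(sf^0)$, which depends on $\Lambda$. Integrate \eqref{nf} along segments and apply Lemma \ref{loop}. For real $f$ of size $K$ with $\int f_+=s$, we find
\[
|\log\cR(f)-F(s)|\le(K\log\Lambda)^C/\Lambda,\qquad|F(s)|\le C_s(\log\Lambda)^C.
\]
If $f$ is complex and $s=\int f_+$ is real, then $|\cR(f)|\le e^{CK^C}\cR(\Re f)$. With Vitali's theorem this gives
\begin{equation}\label{cplx}
e^{-F(s)}\cR(f)\to1,\qquad e^{-F(s)}|\cR(f)|\le e^{CK^C}.
\end{equation}
It remains to prove that $F(s)\to0$. We will show that for every $s$,
\begin{equation}\label{shift}
F(s)-F(s-2\pi ab)\to0 .
\end{equation}
This is enough. Indeed, let $f^R=R^{-1}f^0(\cdot/R)$. The function $s\mapsto\log\cR(sf^R)+\frac{s^2}2\cB(f^R,f^R)$ is convex, and it equals $F(s)+o(1)+O(s^2/R)$. By \eqref{shift} and $F(0)=0$, $F$ tends to zero on $2\pi ab\,\mathbb Z$. By convexity it tends to zero everywhere.

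\subsubsection{Removing a pair of particles}
The loop equation cannot give \eqref{shift}, because it preserves the number of particles. We use instead a residue identity, modeled on the jump relation in the Riemann--Hilbert problem for orthogonal polynomials. Replacing $\ell$ by $\ell+sf^0$, we may assume that $s=0$. The only additional property of $\ell$ that we use is that it is holomorphic in a strip, with the same bounds. Let
\[
P(x)=e^{\ii ab/(x+\ii)}\frac{\Gamma(a-\ii x)\Gamma(b-\ii x)}{\Gamma(-\ii x)\Gamma(g-\ii x)},\qquad B(\tau)=\big(\hat A(\tau)-\hat A(0)e^{-\tau}\big)1_{\tau>0}.
\]
In a thin strip around $\R$, the function $P$ has only a simple zero at $0$, and $P=1+O(x^{-2})$. For $\Im x>0$ we have $\log P(x)=-\frac1{2\pi}\int e^{\ii x\tau}B(\tau)d\tau$. Take $\delta>0$ small and $\Upsilon(w)=e^{-M(\cosh w-1)}$ with $M>0$. Consider
\[
\mathcal I=\Big(\int_{\R-\ii\delta}-\int_{\R+\ii\delta}\Big)^{\otimes2}\Upsilon(w)\Upsilon(w')\,\bE\Big[\prod_i\frac1{P(w-k_i)P(w'-l_i)}\Big]dw\,dw'.
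\]
We evaluate $\mathcal I$ in two ways. All the test functions below have size polynomial in $|w|+|w'|$, so \eqref{cplx} justifies dominated convergence.

When both variables are on the upper line, the expectation is $\bE e^{n(f^\uparrow)}$, where
\[
f^\uparrow(k)=\frac1{2\pi}\int e^{-\ii k\tau}B(\tau)\,\mathbf e(\tau)\,d\tau,\qquad\mathbf e(\tau)=(e^{\ii w\tau},e^{\ii w'\tau}).
\]
We have $\int f^\uparrow_+=0$, and $\cB(f^\uparrow,f^\uparrow)=0$ because the spectrum is one-sided. So the expectation tends to $\mathcal G(w,w')=\exp\cB(f^\uparrow,\ell)$. Since $\int\log|P(x-\ii\delta)|dx=2\pi\delta$, taking absolute values shows that the other three terms of $\mathcal I$ are $O(e^{-c\Lambda})$. Shifting the argument of $\ell$ continues $\mathcal G$ holomorphically, without zeros, to $|\Im w|,|\Im w'|\le\delta$. Therefore
\[
\mathcal I\to\mathcal I_\infty:=\iint_{\R^2}\Upsilon(w)\Upsilon(w')\mathcal G(w,w')\,dw\,dw',
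\]
and $\mathcal I_\infty\ne0$ if $M$ is large.

On the other hand, for each fixed number of particles, take the residues at $w=k_i$ and $w'=l_{i'}$. Treat these two particles as integration variables $w,w'$, and move both to the lower line. This is allowed because $e^{-V}/P$ is holomorphic in the strip. Summing over the number of particles gives
\[
\mathcal I=\Big(\frac{\ii e^\Lambda}{\Gamma(g)P'(0)}\Big)^2\iint_{(\R-\ii\delta)^2}\Upsilon(w)\Upsilon(w')\,e^{\ell_1(w)+\ell_2(w')-V^\times(w-w')}\,\bE e^{n(f^\downarrow)}\,dw\,dw'.
\]
Here $f^\downarrow_1(k)=-\log P(w-k)-V(w-k)-V^\times(w'-k)$, and $f_2^\downarrow$ is obtained by exchanging $w$ and $w'$. This pair is admissible. Let $\hat{\mathbf V}$ be the $2\times2$ matrix with diagonal entries $\hat V$ and off-diagonal entries $\hat V^\times$. Then, with a principal value at $\tau=0$,
\[
f^\downarrow(k)=\frac1{2\pi}\int e^{-\ii k\tau}\big(B(\tau)-\hat{\mathbf V}(\tau)\big)\mathbf e(\tau)\,d\tau,\qquad\int f_+^\downarrow=-2\pi ab.
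\]
The form $\cB$ has symbol $\hat{\mathbf V}^{-1}$, so Plancherel's formula gives
\begin{align*}
\cB(f^\downarrow,\Lambda+\ell)&=\log\mathcal G(w,w')-\ell_1(w)-\ell_2(w')-2\Lambda,\\
\tfrac12\cB(f^\downarrow,f^\downarrow)&=\frac1{2\pi}\int_0^\infty\mathbf e(-\tau)\cdot(\hat{\mathbf V}-B)\mathbf e(\tau)\,d\tau=2ab+V^\times(w-w')-V^\times(0).
\end{align*}
To justify the first line, replace $\ell$ by $e^{-\epsilon x^2}\ell$ and let $\epsilon\to0$. Now $P'(0)=-\ii e^{ab}\Gamma(a)\Gamma(b)/\Gamma(g)$ and $e^{-V^\times(0)}=\Gamma(a)^2\Gamma(b)^2$, so all the constants cancel. We get $\mathcal I=e^{F(-2\pi ab)}(\mathcal I_\infty+o(1))$, which proves \eqref{shift}. \qed

\section{Identification of the limit: Proof of Theorems \ref{main} and \ref{multi}}\label{s:end}

Apply Proposition \ref{fact} with $z_1=0$ and $z_2=\infty$. For $a,b\in(0,g)$ and $|p|<g$,
\begin{equation}\label{twopt}
Z_{a,b}(p)=\mathcal C_{a,b}(\lambda)\,\lambda^{p^2(a+b)/(4gab)}\big(G_a(a-p)G_b(b+p)+o(1)\big),
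\end{equation}
where $\mathcal C_{a,b}(\lambda)>0$ does not depend on $p$. When $a+b=g$, Propositions \ref{exact} and \ref{szego} and the computation in the appendix give
\begin{equation}\label{ratio}
\frac{Z_{a,b}(p)}{Z_{a,b}(0)}\sim\lambda^{p^2/(4ab)}\,\frac{G_a^*(a-p)G^*_b(b+p)}{G^*_a(a)G_b^*(b)}.
\end{equation}
So $G_a(a-p)G_b(b+p)$ is a constant multiple of $G^*_a(a-p)G^*_b(b+p)$. The constant is not zero, since $G_a$ and $G_b$ are analytic and equal to $1$ at the origin. By evenness, $G_a$ is then positive on $(-g-a,g+a)$. Thus $H_a=\log(G_a/G_a^*)$ is even and analytic on this interval, $H_a(0)=0$, and
\begin{equation}\label{R1}
H_a(\alpha)+H_{g-a}(g-\alpha)\ \text{ is constant for }|\alpha-a|<g .
\end{equation}
Since $H_{g-a}$ is even, \eqref{R1} gives $H_a(g+x)=H_a(g-x)$ for $|x|<a$. Hence $H_a$ is the restriction of a smooth, even, $2g$-periodic function:
\[
H_a(\alpha)=\sum_{n\ge0}h_n(a)\cos(\pi n\alpha/g).
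\]

We now use the reflection identity of Proposition \ref{exact}, for arbitrary $a,b\in(0,g)$. Together with \eqref{twopt}, it shows that $G_a(a-p)/G_a(a+p)$ does not depend on $a$. The same is true of $G_a^*$, because
\[
\frac{\cosh(a-p)t-\cosh(a+p)t}{\sinh at}=-2\sinh pt,\qquad\frac{\Delta(a-p)-\Delta(a+p)}a=-\frac pg .
\]
So $H_a(a-p)-H_a(a+p)$ does not depend on $a$. As $p$ runs over a full period, the numbers $r_n=h_n(a)\sin(\pi na/g)$ do not depend on $a\in(0,g)$. For $n\ge2$, the choice $a=g/n$ gives $r_n=0$. When $a/g$ is irrational we therefore have
\[
H_a(\alpha)=r_1\,\frac{\cos(\pi\alpha/g)-1}{\sin(\pi a/g)} .
\]
By Proposition \ref{exist}, $H_a''(0)$ stays bounded as $a\uparrow g$, so $r_1=0$. Thus $G_a=G_a^*$ for a dense set of $a\in(0,g)$, and Proposition \ref{cont} gives Theorem \ref{main}.

The circle with activity $\lambda$ has profile $\lambda\cosh^{g-1}t_l$ in each coordinate $t_l$, and $\psi_0(t_l)=\log|u-z_l|-\log2$. Apply Proposition \ref{fact} with $a_l=1-g$ and $\kappa_l=2^{1-g}$. The powers of $2$ cancel, and the powers of $d_{ll'}$ cancel the prefactor in \eqref{corr}. Since $G_{1-g}=G$, Theorem \ref{multi} follows. \qed

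\appendix
\section{Explicit computation of the Szeg\H o constant}

We prove \eqref{ratio}. By Stirling's formula, $f=\ell^p-\ell^0$ is admissible. By Proposition \ref{szego},
\[
\log\frac{Z_{a,b}(p)}{Z_{a,b}(0)}=\cB\Big(f,\Lambda+\frac{\ell^0+\ell^p}2\Big)+o(1).
\]
For $\tau>0$ we have $\hat\ell^p_-=2\pi d(\tau)e^{-g\tau/2}\cosh(p\tau/2)$ and $\hat\ell^p_+=\hat\ell^p_--2\pi d(\tau)e^{-\tau/2}$. In particular $\int V_+^{-1}f_+=\kappa:=p^2/(4ab)$. Since $\ell_+^p(k)=\log2\pi-(1-g)\log|k|+o(1)$ at infinity,
\[
\ell^p_+(k)=\log2\pi+\int_0^\infty\Big[\frac{\hat\ell^p_+(\tau)}\pi\cos k\tau-(1-g)\frac{e^{-\tau}}\tau\Big]d\tau .
\]
Therefore
\begin{equation}\label{A1}
\cB\Big(f,\Lambda+\frac{\ell^0+\ell^p}2\Big)=\kappa\log\frac{2\pi\lambda}{\Gamma(g)}+\int_0^\infty\big[I(\tau)-\kappa(1-g)e^{-\tau}\big]\frac{d\tau}\tau,
\end{equation}
where, by \eqref{symb} and $a+b=g$,
\begin{gather*}
I(\tau)=\frac\tau{2\pi}\sum_\pm\frac{(\hat\ell^p_\pm)^2-(\hat\ell^0_\pm)^2}{\hat V_\pm}=\frac{e^{(1-g)\tau/2}J(\tau)-2J(\tau/2)}{4\sinh(\tau/2)\sinh(g\tau/2)},\\
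J(\tau)=(\cosh p\tau-1)(\coth a\tau+\coth b\tau).
\end{gather*}
On the other hand,
\[
\frac{\cosh(a-p)\tau}{\sinh a\tau}+\frac{\cosh(b+p)\tau}{\sinh b\tau}=\cosh(p\tau)(\coth a\tau+\coth b\tau).
\]
By \eqref{Gstar}, the logarithm of the right side of \eqref{ratio} is thus given by \eqref{A1} with $I$ replaced by
\[
I^*(\tau)=\frac{\mathsf N(\tau)J(\tau)}{4\sinh(\tau)\sinh(g\tau)}-\frac\kappa\tau .
\]
Since $\mathsf N(\tau)=4e^{(1-g)\tau/2}\cosh(\tau/2)\cosh(g\tau/2)-2$, we have
\[
I(\tau)-I^*(\tau)=u(\tau)-u(\tau/2),\qquad u(\tau)=\frac{J(\tau)}{2\sinh(\tau)\sinh(g\tau)}-\frac\kappa\tau .
\]
The function $u(\tau)/\tau$ is integrable on $(0,\infty)$, so $\int_0^\infty(I-I^*)\,d\tau/\tau=0$. This proves \eqref{ratio}.

\end{document}
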